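\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{pro}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{\sc Remark}
\newtheorem*{dei}{\sc Definition}

\newcommand{\Po}{\mathcal{P}}
\newcommand{\C}{\mathcal{C}om}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\rH}{\widetilde{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}

\title{\bf Torsion in the homology of partition posets with small blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integral homology of the posets of partitions whose blocks have at most two elements, that is, of the matching complexes. Every cyclic group of odd prime power order is a direct summand of the homology of some matching complex, and every odd prime occurs as torsion in all but finitely many of them. Every prime occurs in the homology of the chessboard complexes. Hence, for every prime $p$, the ideal of $2\times2$ minors of a large generic matrix has different Betti numbers in characteristics $p$ and $0$.
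\end{abstract}

\maketitle

\section*{Introduction}

B.~Vallette \cite{V} attached partition posets to any set operad and showed that, for a basic-set operad, they are Cohen--Macaulay exactly when the operad is Koszul. His method works over $\Z$, where it gives free homology concentrated in one degree. It also covers the congruence conditions on block sizes of P.~Hanlon and M.~Wachs \cite{HW}. It does not cover an upper bound on block sizes, and there the integral homology has remained obscure even for the bound two.

The partitions of $[n]=\{1,\dots,n\}$ into blocks of size at most two form the \emph{matching complex} $M_n$. Its bipartite analogue is the \emph{chessboard complex} $M_{a,b}$. We refer to \cite{BLVZ,W} for their history. Their rational homology was computed by S.~Bouc \cite{Bo} and by J.~Friedman and P.~Hanlon \cite{FH}. Torsion has been found one prime at a time. Bouc discovered $3$-torsion in $M_7$, and J.~Shareshian and M.~Wachs \cite{SW} showed that $3$-torsion pervades both families. Building on a computation of J.~Andersen \cite{An}, J.~Jonsson found $5$-torsion in $M_{14}$ \cite{J1}. He then detected by computer $7$-, $11$- and $13$-torsion in $M_{23}$, $M_{47}$ and $M_{62}$ \cite{J2}. To our knowledge, it was not known whether infinitely many primes occur, nor whether the exponent of the $p$-part is bounded. The same groups govern the syzygies of $2\times 2$ minors \cite{RR}, whose Betti numbers were shown to jump in characteristic $3$ by M.~Hashimoto \cite{Ha}.\\

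In this article, we answer these questions. Let $p=2r+1$ be an odd prime.
\begin{itemize}
\item[$\triangleright$] The group $\Z/p$ is a direct summand of $\rH_{\binom{r+2}{2}-2}(M_{(r+2)^2-2})$ (Theorem~\ref{first}). This extends to all odd primes the pattern of Jonsson's examples.
\item[$\triangleright$] For every $\ell\geqslant1$, the group $\Z/p^\ell$ is a direct summand of the homology of some $M_n$ (Theorem~\ref{powers}).
\item[$\triangleright$] There is $p$-torsion in the homology of $M_n$ for all large $n$ (Theorem~\ref{large}).
\item[$\triangleright$] There is $p$-torsion in the homology of $M_{2p-1,\,3p-4}$, and $2$-torsion in that of $M_{7,8}$ (Theorem~\ref{chess}).
\end{itemize}
It follows that every finite abelian group of odd order is a direct summand of the homology of the posets of pointed, or ordered, partitions of $[n]$ with blocks of size at most two, for all large $n$ (Corollary~\ref{operads}). It also follows that Hashimoto's phenomenon occurs in every positive characteristic (Corollary~\ref{minors}). We do not decide whether matching complexes can have $2$-torsion.\\

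The Laplacians of these complexes have known integer eigenvalues \cite{DW,FH}, and it is classical that determinants of Laplacians measure torsion (see \cite{Ka}). The obstacle is that torsion in different degrees cancels, and mixes with the discriminants of the free part. We remove it by applying $\Hom(P,-)$ for a projective module $P$ of the symmetric group, chosen so that only a $1\times1$ or $2\times2$ matrix survives. Jonsson \cite{J2} already cut the complex into summands, by means of subgroups. Our modules come from block theory. To reach the prime $2$, we deform the chessboard complex over the Hecke algebra and work at a fourth root of unity.\\

Sections 1 and 2 recall what we need about the complexes and about projective modules. Section 3 treats the matching complexes and Section 4 the chessboard complexes. Applications are gathered in Section 5. The Hecke deformation is constructed in the Appendix.\\

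Homology has integer coefficients unless otherwise stated. We write $\Z_p$ for the $p$-adic integers and $\nu_p$ for their valuation.

\tableofcontents

\section{Partitions with small blocks}

\subsection{Matching and chessboard complexes}

\begin{dei}[Matching complex, chessboard complex]
The faces of $M_n$ are the sets of pairwise disjoint edges of the complete graph on $[n]$. The complex $M_{a,b}$ is defined in the same way from the complete bipartite graph on $[a]\sqcup[b]$.
\end{dei}

Let $C_k(n)$, for $k\geqslant0$, be the group of oriented chains of $M_n$ spanned by the matchings with $k$ edges. Let $\partial$ be the boundary map and $\delta$ its transpose. The homology in degree $k$ is $H_k(n):=\rH_{k-1}(M_n)$. The complex $C(a,b)$ is defined likewise.

\subsection{Operadic version}

Let $\Po$ be a set operad such that $\Po_1$ is a point and $\Po_2$ has $m$ elements, $1\leqslant m<\infty$. A \emph{$\Po$-partition} of $[n]$ is a set partition in which each block $I$ carries an element of $\Po(I)$. These are ordered by operadic refinement \cite{V}, and the partition into singletons is the largest element $\hat1$.

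\begin{dei}[The poset $\Pi^{\leqslant2}_\Po(n)$]
This is the poset of $\Po$-partitions of $[n]$, other than $\hat1$, whose blocks have at most two elements. Its homology is the reduced homology of its order complex.
\end{dei}

For the commutative operad $\C$, it is the dual of the face poset of $M_n$. The general case is an instance of the inflation formula of \cite{BWW}.

\begin{pro}\label{split}
Up to shifts of degree, the homology of $\Pi^{\leqslant2}_\Po(n)$ is the direct sum, over all matchings $\sigma$ of $[n]$, of $(m-1)^{|\sigma|}$ copies of $H_*(n-2|\sigma|)$.
\end{pro}

\begin{proof}
The poset is dual to the face poset of the complex of matchings whose edges $I$ are labelled by $\Po(I)$. Choose $e_I\in\Po(I)$ and use the basis of $\Z[\Po(I)]$ formed by $e_I$ and the differences $e-e_I$. The differences have zero boundary. So the chain complex splits according to the set $\sigma$ of edges carrying a difference and to the choice of these differences.
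\end{proof}

\subsection{The Laplacian}

For a partition $\lambda$ of the integer $n$, let $S^\lambda$ be the irreducible representation of $\Sy_n$ and $\lambda'$ the conjugate partition. The box in row $i$ and column $j$ has \emph{content} $j-i$. We write $c(\lambda)$ for the sum of the contents, so that $c(\lambda')=-c(\lambda)$. The sum of all transpositions acts on $S^\lambda$ by $c(\lambda)$.

\begin{thm}[{\cite{Bo,DW}}]\label{known}
$ $
\begin{enumerate}
\item The multiplicity $m_k(\lambda)$ of $S^\lambda$ in $C_k(n)\otimes\Q$ is the number of partitions $\rho$ of $2k$, with Frobenius symbol of the form $(a_1+1,\dots,a_s+1\,|\,a_1,\dots,a_s)$, such that $\lambda/\rho$ is a horizontal strip.
\item The operator $\delta\partial+\partial\delta$ is the action of the sum of all transpositions.
\item The representation $H_*(n)\otimes\Q$ is the sum of the $S^\lambda$ with $\lambda=\lambda'$.
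\end{enumerate}
\end{thm}

We say that $\lambda$ \emph{occurs} if some $m_k(\lambda)$ is nonzero. In that case
\begin{equation}\label{occur}
c(\lambda)\geqslant0\qquad\text{and}\qquad\lambda_1\geqslant\lambda'_1 .
\end{equation}
The first inequality holds because the Laplacian is positive semidefinite. For the second, either $\rho$ is empty and $\lambda$ is a row, or $\lambda_1\geqslant\rho_1=\rho_1'+1\geqslant\lambda_1'$.

\section{Projective modules of the symmetric groups}

In Sections 2 and 3, $p=2r+1$ is an odd prime. General references are \cite{JK,Ma}.

\subsection{Beads and residues}

The \emph{beads} of $\lambda$ are the integers $\lambda_i-i$, $i\geqslant1$. We put $\lambda(x)=1$ if $x$ is a bead and $\lambda(x)=0$ otherwise. Adding a box of content $x$ moves a bead from $x-1$ to $x$. One has $\lambda=\lambda'$ if and only if $\lambda(x)+\lambda(-1-x)=1$ for all $x$.

Let $P$ be a finitely generated projective $\Z_p\Sy_n$-module. We write $[P:\lambda]$ for the multiplicity of $S^\lambda$ in $P\otimes\Q_p$, and call $\lambda$ a \emph{constituent} of $P$ if it is nonzero. The module $P$ is determined by its character. In particular it is isomorphic to its dual. There are decompositions into projective modules
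$$\Ind_{\Sy_n}^{\Sy_{n+1}}P=\bigoplus_{j\in\Z/p}F_jP,\qquad \Res_{\Sy_{n-1}}^{\Sy_n}P=\bigoplus_{j\in\Z/p}E_jP .$$
On characters, $F_j$ adds and $E_j$ removes, in all possible ways, a box of \emph{residue} $j$, that is, of content $j$ modulo $p$.

\subsection{Blocks of weight one}

Let $\He_n$ be the Hecke algebra over $\Z[v^{\pm1}]$, with generators $T_m$ satisfying the braid relations and $T_m^2=(v-v^{-1})T_m+1$. Put $q=v^2$.

\begin{thm}[{\cite{JK,Ja}}]\label{one}
Let $\kappa$ be an $e$-core, and let $\lambda$ and $\mu$ be obtained by adding to $\kappa$ rim $e$-hooks of consecutive leg lengths. There is a projective module with constituents $\lambda$ and $\mu$, each of multiplicity one, in each of the following cases:
\begin{enumerate}
\item over $\Z_p\Sy_n$, when $e=p$;
\item over $\He_n\otimes\mathbb{C}[[v-v_0]]$, when $v_0^2$ is a primitive $e$-th root of unity.
\end{enumerate}
\end{thm}

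Let $i,j\geqslant1$ and $e=i+j+1$. The rectangles $(j^{\,i+1})$ and $((j+1)^i)$ are $e$-cores. The theorem applies to the first with leg lengths $i$, $i+1$, and to the second with leg lengths $i$, $i-1$. This gives the two pairs
\begin{align}
\lambda^+&=(2j+1,(j+1)^i), & \lambda^-&=(j^{\,i+2},1^{i+1}),\label{lam}\\
\pi^+&=((j+1)^{i+1},1^i), & \pi^-&=(2j+3,(j+2)^{i-1}).\label{pi}
\end{align}

\subsection{Rouquier blocks}

The integer $u+pm$, with $0\leqslant u<p$, is said to lie on \emph{runner} $u$ and in \emph{row} $m$. Choose integers $0=h_0<h_1<\dots<h_r$ and put $h_{-s}=-h_s$. Let $\kappa$ be the $p$-core whose beads on runner $r+s$ fill the rows $m<h_s$, for $-r\leqslant s\leqslant r$. The symmetry $x\mapsto-1-x$ shows that $\kappa=\kappa'$. Summing the diagonal hook lengths gives
\begin{equation}\label{size}
|\kappa|=\sum_{s=1}^r(ph_s^2+2sh_s).
\end{equation}

Let $\kappa[\beta,\alpha]$ be the partition with core $\kappa$ whose $p$-quotient is $\beta$ on runner $r-1$, $\alpha$ on runner $r$, and empty elsewhere. Moving a bead from $x$ to $x+p$ increases $c$ by $p(x+r+1)$. Therefore
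\begin{equation}\label{content}
c(\kappa[\beta,\alpha])=p^2\big(c(\alpha)+c(\beta)\big)-p(ph_1+1)|\beta| .
\end{equation}

\begin{thm}[Turner \cite{T}]\label{rock}
Suppose that $h_{s+1}-h_s\geqslant w-1$ for all $s$. For every projective $\Z_p\Sy_w$-module $Q$, there is a projective $\Z_p\Sy_{|\kappa|+pw}$-module $\widetilde Q$ whose constituents are all of the form $\kappa[\beta,\alpha]$, with
$$\big[\widetilde Q:\kappa[\beta,\alpha]\big]=\sum_{\nu}[Q:\nu]\,c^{\nu}_{\alpha,\beta'},$$
where the $c^\nu_{\alpha,\beta'}$ are the Littlewood--Richardson coefficients.
\end{thm}

\begin{rem}
This is read off from Turner's formula for the decomposition numbers of a Rouquier block in terms of those of the Schur algebras. That formula gives such a projective module whenever $Q\otimes\mathrm{sgn}$ is a Young module, and every projective $\Z_p\Sy_w$-module is a sum of Young modules. For $w<p$ the result is in \cite{CT}; see also \cite{LM}. The case $w\geqslant p$ is used only in Theorem~\ref{powers} and in Corollary~\ref{operads}.
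\end{rem}

\section{Torsion in the matching complexes}

\subsection{Partitions with one defect}

\begin{dei}[One defect]
A partition $\lambda$ has \emph{one defect} if there are $0\leqslant x_0<x_1$ such that, for $x\geqslant0$, the sum $\lambda(x)+\lambda(-1-x)$ is $0$ at $x_0$, $2$ at $x_1$, and $1$ elsewhere. We then put
$$d(\lambda)=\#\{x\geqslant0:\ x\notin[x_0,x_1],\ \lambda(x)=1\}+\#\{x:\ x_0<x<x_1,\ \lambda(x)=0\}.$$
\end{dei}

\begin{lem}\label{defect}
If $\lambda$ has one defect, then $m_k(\lambda)=1$ when $n-2k$ is $d(\lambda)$ or $d(\lambda)+2$, and $m_k(\lambda)=0$ otherwise.
\end{lem}

\begin{proof}
We count the partitions $\rho$ of Theorem~\ref{known}(1). Let $f_x$ be the number of boxes of content $x$ in $\lambda/\rho$, so that $\rho(x)=\lambda(x)-f_x+f_{x+1}$. The skew shape is a horizontal strip when the intervals $[\rho_i-i,\lambda_i-i]$ are pairwise disjoint, that is, when
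$$0\leqslant f_{x+1}\leqslant1-\lambda(x)\qquad(x\in\Z).$$
The condition on the Frobenius symbol says that $\rho(0)=0$ and $\rho(x)+\rho(-x)=1$ for $x\geqslant1$. Equivalently, $\sum_{|y|\leqslant x}\rho(y)=x$ for all $x\geqslant0$. This reads
$$f_{x+1}-f_{-x}=s_x-\lambda(x)\qquad(x\geqslant0),$$
where $s_x=x-\sum_{y=-x}^{x-1}\lambda(y)$ equals $1$ for $x_0<x\leqslant x_1$ and $0$ otherwise. Conversely, a finitely supported solution $f$ of these two conditions gives $\rho(x)\leqslant1$ for all $x$. Hence $\rho(x)\in\{0,1\}$, and $f$ defines a partition $\rho$ as required.

The pairs $(f_{x+1},f_{-x})$, $x\geqslant 0$, can be chosen independently. For $x\neq x_0,x_1$, the pair must be $(0,1-s_x)$ if $\lambda(x)=1$, and $(s_x,0)$ if $\lambda(x)=0$. For $x=x_1$ it must be $(0,0)$. For $x=x_0$ it is $(0,0)$ or $(1,1)$. So there are two solutions, and $n-2k=\sum f_x$ takes the stated values.
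\end{proof}

\subsection{Complexes with two terms}

For a projective $\Z_p\Sy_n$-module $P$, we abbreviate $\Hom_{\Z_p\Sy_n}(P,X\otimes\Z_p)$ to $\Hom(P,X)$. This functor is exact, and $\Hom(P,X)$ is a direct summand of a finite sum of copies of $X\otimes\Z_p$.

\begin{pro}\label{two}
Suppose that every constituent $\lambda$ of $P$ which occurs has $c(\lambda)\neq0$ and occurs only in degrees $k$ and $k-1$. Then $\Hom(P,H_j(n))=0$ for $j\neq k-1$. The module $\Hom(P,H_{k-1}(n))$ is the cokernel of a square matrix of size $\sum_\lambda[P:\lambda]\,m_k(\lambda)$, and its length is
$$\frac12\sum_{\lambda\ \mathrm{occurring}}[P:\lambda]\,m_k(\lambda)\,\nu_p(c(\lambda)).$$
\end{pro}

\begin{proof}
The complex $\Hom(P,C(n))$ consists of free $\Z_p$-modules and vanishes outside degrees $k$ and $k-1$. Its Laplacian is invertible over $\Q_p$, so $\partial$ is a nonsingular square matrix of the stated size. In degree $k$ the Laplacian is $\delta\partial$. Therefore
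$$\nu_p(\det\delta)+\nu_p(\det\partial)=\sum_{\lambda\ \mathrm{occurring}}[P:\lambda]\,m_k(\lambda)\,\nu_p(c(\lambda)).$$
The map $\Hom(P,\delta)$ is the transpose of $\Hom(P^*,\partial)$, and $P^*\cong P$. So the two terms on the left are equal.
\end{proof}

\subsection{Every odd prime}

\begin{thm}\label{first}
Let $p=2r+1$ be prime and $n=(r+2)^2-2$. Then $\Z/p$ is a direct summand of $\rH_{\binom{r+2}{2}-2}(M_n)$.
\end{thm}

\begin{proof}
Take $i=j=r$ in \eqref{lam}. Let $Q$ be the projective module with constituents
$$\lambda^+=(2r+1,(r+1)^r),\qquad\lambda^-=(r^{\,r+2},1^{r+1}),$$
and put $P=F_0F_1\cdots F_rQ$. This is a projective $\Z_p\Sy_n$-module.

The constituents of $P$ obtained from $\lambda^-$ have at least $2r+3$ rows and at most $2r+1$ columns. By \eqref{occur}, they do not occur.

The partition $\lambda^+$ has two addable boxes of residue $r$, at $(2,r+2)$ and $(r+2,1)$. Once one of them is chosen, the boxes of residues $r-1,\dots,1$ must be added below it in the same column, because all other addable boxes have residue $0$, $r$ or $r+1$. We obtain
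$$(2r+1,(r+2)^r)\qquad\text{and}\qquad(2r+1,(r+1)^r,1^r).$$
A box of residue $0$ can be added to the first only in row $1$. It can be added to the second, which is self-conjugate, only in row $1$ or column $1$. So the remaining constituents of $P$ are
$$\alpha=(2r+2,(r+2)^r),\qquad\beta=(2r+2,(r+1)^r,1^r),\qquad\beta',$$
each with multiplicity one. We have $c(\alpha)=(r+1)p$ and $c(\beta)=p$. In particular $\beta'$ does not occur.

The nonnegative beads of $\alpha$ are $1,\dots,r$ and $p$, and its empty negative positions are $-1,\dots,-r-1$. So $\alpha$ has one defect, with $(x_0,x_1)=(0,p)$ and $d(\alpha)=r$. The nonnegative beads of $\beta$ are $0,\dots,r-1$ and $p$, and its empty negative positions are $-1,\dots,-r$ and $-p$. So $\beta$ has one defect, with $(x_0,x_1)=(p-1,p)$ and $d(\beta)=r$.

By Lemma~\ref{defect}, both occur exactly in the degrees $k=(n-r)/2=\binom{r+2}{2}$ and $k-1$. Proposition~\ref{two} shows that $\Hom(P,H_{k-1}(n))$ has length $\frac12(1+1)=1$.
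\end{proof}

\subsection{Every odd prime power}

\begin{dei}[Module of level $\ell$]
A projective module has \emph{level} $\ell$ if it has a constituent $\lambda$ of multiplicity one, with one defect and with $c(\lambda)=p^{2\ell}$, and if all its other constituents have $c<0$.
\end{dei}

The regular module $\Z_p\Sy_2$ has level $0$, with $\lambda=(2)$.

\begin{lem}\label{inflate}
Let $Q$ be a $\Z_p\Sy_w$-module of level $\ell$. If $h_{s+1}-h_s\geqslant w^2$ for all $s$, then $\widetilde Q$ has level $\ell+1$. For $Q=\Z_p\Sy_2$, this holds for all $0<h_1<\dots<h_r$.
\end{lem}

\begin{proof}
By \eqref{content}, the constituents $\kappa[\beta,\alpha]$ with $\beta\neq\emptyset$ have $c<0$. In the first case this is because $c(\alpha)+c(\beta)\leqslant w^2\leqslant h_1$. In the second it is because $c(\alpha)+c(\beta)\leqslant1\leqslant h_1$.

The partition $\kappa[\emptyset,\alpha]$ has multiplicity $[Q:\alpha]$ and content sum $p^2c(\alpha)$. Finally, the symmetry $x\mapsto-1-x$ preserves runner $r$ and acts on its rows by $m\mapsto-1-m$. So if $\lambda$ has one defect at $(x_0,x_1)$, then $\kappa[\emptyset,\lambda]$ has one defect at $(r+px_0,\,r+px_1)$.
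\end{proof}

\begin{thm}\label{powers}
For every odd prime $p$ and every $\ell\geqslant1$, there are infinitely many even $n$, and infinitely many odd $n$, such that $\Z/p^\ell$ is a direct summand of $\rH_*(M_n)$.
\end{thm}

\begin{proof}
Lemma~\ref{inflate} produces modules $P$ of level $\ell$ by induction. At the last step $h_r$ may be any large integer. By \eqref{size}, increasing it by one changes the parity of $n$.

By \eqref{occur} and Lemma~\ref{defect}, Proposition~\ref{two} applies to $P$, with a matrix of size one. Its cokernel has length $\frac12\nu_p(p^{2\ell})=\ell$, so it is $\Z/p^\ell$.
\end{proof}

\subsection{All large values of $n$}

Call a projective $\Z_p\Sy_n$-module $P$ \emph{admissible} if it has no self-conjugate constituent. By Theorem~\ref{known}(3), the groups $\Hom(P,H_k(n))$ are then finite, and we put
$$\chi(P)=\sum_k(-1)^k\operatorname{length}\Hom(P,H_k(n)).$$
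If $\chi(P)\neq0$, then $\rH_*(M_n)$ has $p$-torsion. If all constituents of $P$ have $c\not\equiv0\pmod p$, then the Laplacian of $\Hom(P,C(n))$ is invertible, so $P$ is admissible and $\chi(P)=0$.

Sorting the matchings of $[n+1]$ according to whether they cover $n+1$ gives Bouc's exact sequence of $\Sy_n$-complexes
$$0\to C_k(n)\to\Res C_k(n+1)\to\Ind C_{k-1}(n-1)\to0.$$
Since $\Ind$ is both left and right adjoint to $\Res$, we get
\begin{equation}\label{les}
\chi(\Ind P)=\chi(P)-\chi(\Res P)
\end{equation}
whenever the three modules are admissible.

\begin{thm}\label{large}
For every odd prime $p$, the homology of $M_n$ has $p$-torsion for all sufficiently large $n$.
\end{thm}

\begin{proof}
For $p=3$ this is proved in \cite{SW}, so let $r\geqslant2$. Choose $0<h_1<\dots<h_r$ and let $P_0=\widetilde Q$ for $Q=\Z_p\Sy_2$. This is a module of level $1$ over $\Z_p\Sy_N$, where $N=|\kappa|+2p$. It is admissible, and $\chi(P_0)=\pm1$ by Proposition~\ref{two}.

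The constituents of $P_0$ agree with $\kappa$ on runners $0$ and $p-1$. So each of them has exactly $t=2h_r+1$ addable boxes of residue $0$, and no removable box of residue $0$. Put $P_s=F_0^{\,s}P_0$ for $0\leqslant s\leqslant t$. A constituent of $P_s$ is obtained from a constituent $\mu$ of $P_0$ by adding $s$ of these $t$ boxes. One recovers $\mu$ by removing all removable boxes of residue $0$. This operation commutes with conjugation, so $P_s$ is admissible.

Counting subsets shows that $E_0P_0=0$ and that $E_0P_s$ has the character of $s(t-s+1)$ copies of $P_{s-1}$. By \eqref{content}, all constituents of $P_s$ have $c\equiv0\pmod p$. Hence $F_jP_s$ and $E_jP_s$ are admissible with $\chi=0$ for $j\neq0$. Equation \eqref{les} becomes
$$\chi(P_{s+1})=\chi(P_s)-s(t-s+1)\,\chi(P_{s-1}).$$
Thus $g(y)=\sum_s\chi(P_s)y^s/s!$ satisfies $(1-y^2)g'=(1-ty)g$, and
$$g(y)=\pm(1+y)(1-y^2)^{h_r}.$$
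All coefficients of $g$ up to degree $t$ are nonzero. So $M_n$ has $p$-torsion whenever $N\leqslant n\leqslant N+2h_r+1$.

These intervals cover all large $n$. Indeed, fix $h_s=s$ for $s\leqslant r-2$ and start from $h_{r-1}=r-1$. Take $h_r$ maximal subject to $N\leqslant n$. By \eqref{size}, $n-N=O(h_r)$. Now increase $h_{r-1}$ as far as $N\leqslant n$ allows. Then $h_{r-1}$ and $n-N$ are both $O(\sqrt{h_r})$. For large $n$ we therefore have $h_{r-1}<h_r$ and $n-N\leqslant2h_r+1$.
\end{proof}

\section{Torsion in the chessboard complexes}

\subsection{The deformed complex}

Let $[m]_q=(q^m-1)/(q-1)$. For a partition $\lambda$, let $Z_\lambda$ be the sum of $q^{x}$ over the contents $x$ of its boxes. The following result is proved in the Appendix.

\begin{thm}\label{hecke}
There are $\He_a\otimes\He_b$-modules $D_k$, free of finite rank over $\Z[v^{\pm1}]$, and module maps $\partial\colon D_k\to D_{k-1}$ and $\delta\colon D_{k-1}\to D_k$ of square zero, with the following properties.
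\begin{enumerate}
\item At $v=1$ we recover $C(a,b)$, twisted by the sign of $\Sy_b$, with its boundary map (up to sign) and the transpose of that map.
\item Over $\Q(v)$, the multiplicity in $D_k$ of the irreducible module $(\lambda,\pi)$ is the number of partitions $\rho$ of $k$ such that $\lambda/\rho$ is a horizontal strip and $\pi/\rho$ is a vertical strip.
\item For $0<k<\min(a,b)$, the operator $\delta\partial+\partial\delta$ acts on this component of $D_k$ by the scalar
$$\big(qZ_\lambda-Z_\pi-q[a-b]_q\big)/(q-1).$$
\end{enumerate}
\end{thm}

\begin{lem}\label{generic}
The ranks of $\partial$ and $\delta$ over $\Q(v)$ are equal to their ranks over $\Q$ at $v=1$.
\end{lem}

\begin{proof}
Over the local ring $\Q[v]_{(v-1)}$, the Hecke algebras are products of matrix algebras. So $(D,\partial)$ splits into multiplicity complexes of free modules, one for each $(\lambda,\pi)$. By \cite{FH}, the total rational homology of $M_{a,b}$ is a multiplicity-free representation of $\Sy_a\times\Sy_b$. Each multiplicity complex therefore has homology of total dimension at most one at $v=1$. A drop in rank would contribute at least two to this dimension. The same argument applies to $\delta$.
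\end{proof}

\subsection{Every prime}

\begin{thm}\label{chess}
Let $i,j\geqslant1$ be such that $e=i+j+1$ is a power of a prime $p$, possibly $2$. Put $K=(i+1)(j+1)$. Then $\rH_{K-2}(M_{K+j,\,K+i})$ has an element of order $p$.
\end{thm}

\begin{proof}
Let $a=K+j$ and $b=K+i$. Choose a root of unity $v_0$ of $p$-power order whose square has order $e$, and extend scalars to $\mathbb{C}[[v-v_0]]$. Let $P$ be the tensor product of the projective modules given by \eqref{lam} and \eqref{pi}. It has four constituents $(\lambda^\pm,\pi^\pm)$. We apply Theorem~\ref{hecke}(2) to each.

If $\pi^-/\rho$ is a vertical strip, then $\rho_1\geqslant2j+2$, so $\rho$ is contained in neither $\lambda^+$ nor $\lambda^-$. If $\lambda^-/\rho$ is a horizontal strip, then $\rho$ has at least $2i+2$ rows, so it is not contained in $\pi^+$. For $(\lambda^+,\pi^+)$, the partition $\rho$ lies in the rectangle $R=((j+1)^{i+1})$, and contains every box of $R$ outside the last row and every box outside the last column. So $\rho$ is $R$, or $R$ without its corner, and both are allowed. Hence $\Hom(P,D_k)$ has rank one for $k=K,K-1$ and is zero otherwise.

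We have $Z_R=q^{-i}[i+1]_q[j+1]_q$, and
$$Z_{\lambda^+}=Z_R+q^{j+1}[j]_q,\qquad Z_{\pi^+}=Z_R+q^{-2i}[i]_q .$$
Substituting in Theorem~\ref{hecke}(3), we find that $\delta\partial$ acts on $\Hom(P,D_K)$ by
$$\frac{q^{2j+2}-2q^{j-i+1}+q^{-2i}}{(q-1)^2}=q^{-2i}[e]_q^2 .$$
This is nonzero and vanishes at $v_0$. Since $P$ is a summand of a free module, one of the two maps $\partial\colon D_K\to D_{K-1}$ and $\delta\colon D_{K-1}\to D_K$ has smaller rank at $v_0$ than over $\Q(v)$.

There is a ring homomorphism $\Z[v_0]\to\mathbb{F}_p$ sending $v_0$ to $1$. Every minor that vanishes at $v_0$ thus vanishes modulo $p$ at $v=1$. By Lemma~\ref{generic}, the boundary map $C_K(a,b)\to C_{K-1}(a,b)$, or equivalently its transpose, has smaller rank over $\mathbb{F}_p$ than over $\Q$. So its cokernel has $p$-torsion. The torsion subgroup of this cokernel is that of $\rH_{K-2}(M_{a,b})$.
\end{proof}

For $(i,j)=(e-2,1)$, the group is $\rH_{2e-4}(M_{2e-1,\,3e-4})$. One takes $e=p$ for odd $p$, and $e=4$ for $p=2$.

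\begin{rem}
To our knowledge, even torsion in $M_{7,8}$ is already visible in the Smith form computations of \cite{DSV}. In that case only the proof is new.
\end{rem}

\section{Examples}

\subsection{Pointed and ordered partitions}

The operads $\mathcal{P}erm$, $\mathcal{C}om\mathcal{T}rias$, $\mathcal{A}s$, $\mathcal{D}ias$ and $\mathcal{T}rias$ give the pointed, multi-pointed and ordered partitions of \cite{V}. All of them satisfy the second hypothesis below.

\begin{cor}\label{operads}
Let $\Po$ be a set operad as in Section 1.
\begin{enumerate}
\item Every odd prime occurs as torsion in the homology of $\Pi^{\leqslant2}_\Po(n)$ for all large $n$.
\item If $\Po_2$ has at least two elements, then every finite abelian group of odd order is a direct summand of the total homology of $\Pi^{\leqslant2}_\Po(n)$ for all large $n$.
\end{enumerate}
\end{cor}

\begin{proof}
The first point follows from Theorem~\ref{large} and the term $\sigma=\emptyset$ of Proposition~\ref{split}. For the second, fix an odd prime power $p^\ell$. By Theorem~\ref{powers}, choose $n_0$ of each parity such that $\Z/p^\ell$ is a summand of $H_*(n_0)$. By Proposition~\ref{split}, the number of copies of $H_*(n_0)$ in the homology of $\Pi^{\leqslant2}_\Po(n)$ tends to infinity as $n$ does with $n\equiv n_0\pmod2$. So each $\Z/p^\ell$ eventually occurs with any prescribed multiplicity.
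\end{proof}

\subsection{Determinantal ideals}

\begin{cor}\label{minors}
The sum of the Betti numbers of the ideal of $2\times2$ minors is strictly larger in characteristic $p$ than in characteristic $0$ in the following cases:
\begin{enumerate}
\item for a generic $n\times n$ matrix, if $p$ is odd and $n\geqslant4p-7$, or if $p=2$ and $n\geqslant9$;
\item for a generic symmetric $n\times n$ matrix, if $p=2r+1$ and $n\geqslant(r+2)^2-2$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $V$ and $W$ be vector spaces with bases. Consider the modules $R_s=\bigoplus_mS^mV\otimes S^{m+s}W$ over $S(V\otimes W)$. The ring $R_0$ is the quotient by the $2\times2$ minors. The Betti numbers of $R_s$ are computed by a multigraded Koszul complex defined over $\Z$. So in each multidegree they are at least as large in characteristic $p$ as in characteristic $0$. A multidegree component does not change when $V$ and $W$ are enlarged. It therefore suffices to find one size of matrix with a strict inequality.

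If $\dim V\geqslant a$ and $\dim W\geqslant b$, the component of multidegree $(1^a;1^b)$ of the Koszul complex of $R_{b-a}$ is $C(a,b)$, as in \cite{RR}. The ring $R_0$ is a normal affine semigroup ring. Over every field it is Cohen--Macaulay, and its canonical module is spanned by the monomials involving all the variables \cite[\S6.3]{BH}. This module is $R_{\dim V-\dim W}$. Its minimal resolution is dual to that of $R_0$, so the two have the same sum of Betti numbers.

Take $a=2e-1$ and $b=3e-4$, with $\dim V=4e-7$ and $\dim W=3e-4$. Then $\dim V-\dim W=b-a$, and Theorem~\ref{chess} gives the strict inequality. This proves (1).

For (2), let $\dim V=n=(r+2)^2-2$. The complex $C(n)$ is the component of multidegree $(1^n)$ of the Koszul complex of $\bigoplus_{m\equiv n\,(2)}S^mV$ over $S(S^2V)$. This module is the canonical module of the quotient by the $2\times2$ minors. We conclude in the same way by Theorem~\ref{first}.
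\end{proof}

\subsection{Summary}

The table lists groups containing $p$-torsion by Theorems~\ref{first} and~\ref{chess}.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$p$ & \textbf{Matching complex} & \textbf{Chessboard complex}\\ \hline
$2$ & open & $\rH_4(M_{7,8})$\\ \hline
$3$ & $\rH_1(M_7)$ & $\rH_2(M_{5,5})$\\ \hline
$5$ & $\rH_4(M_{14})$ & $\rH_6(M_{9,11})$\\ \hline
$7$ & $\rH_8(M_{23})$ & $\rH_{10}(M_{13,17})$\\ \hline
$11$ & $\rH_{19}(M_{47})$ & $\rH_{18}(M_{21,29})$\\ \hline
$13$ & $\rH_{26}(M_{62})$ & $\rH_{22}(M_{25,35})$\\ \hline
$17$ & $\rH_{43}(M_{98})$ & $\rH_{30}(M_{33,47})$\\ \hline
\end{tabular}
\end{center}

We do not claim that these are the first occurrences of $p$.

\appendix

\section*{Appendix: A Hecke deformation of the chessboard complex}

We prove Theorem~\ref{hecke}. Put $z=v-v^{-1}$. Write $T_m$ and $U_m$ for the generators of the two factors of $\He_a\otimes\He_b$.

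\subsection*{1. The modules}

For $0\leqslant k\leqslant\min(a,b)$, let $D_k$ be generated by an element $x_k$ subject to
$$T_mx_k=U_mx_k\quad(m<k),\qquad T_mx_k=vx_k,\quad U_mx_k=-v^{-1}x_k\quad(m>k).$$
It is induced from a parabolic subalgebra, starting from the regular bimodule $\He_k$, the trivial character of $\He_{a-k}$ and the sign character of $\He_{b-k}$. So it is free over $\Z[v^{\pm1}]$, and the Pieri rules give (2).

At $v=1$, let $T_m$ transpose two rows of the board and let $-U_m$ transpose two columns. Then $D_k$ becomes $C_k(a,b)$, and $x_k$ becomes the oriented matching $(1,1)\wedge\dots\wedge(k,k)$.

\subsection*{2. The differentials}

Put
\begin{gather*}
A_k=\sum_{l=k}^av^{l-k}T_{l-1}\cdots T_k,\qquad B_k=\sum_{l=k}^b(-v)^{k-l}U_{l-1}\cdots U_k,\\
N_k=\sum_{l=1}^k(T_l\cdots T_{k-1})(U_l\cdots U_{k-1}),
\end{gather*}
and define
$$\delta x_{k-1}=A_kB_kx_k,\qquad\partial x_k=N_kx_{k-1}.$$
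At $v=1$, the map $\delta$ appends an edge in all possible ways, and $\partial$ deletes the $l$-th edge with sign $(-1)^{k-l}$. This gives (1), once we check that the maps are well defined.

The element $A_k$ is the usual coset sum. It sends a vector on which $T_m=v$ for $m>k$ to a vector on which $T_m=v$ for $m\geqslant k$. The same holds for $B_k$ with the eigenvalue $-v^{-1}$. Both commute with the generators of index less than $k-1$. So $\delta$ is well defined.

The element $N_k$ commutes with the generators of index greater than $k$. We must show that $T_m-U_m$ kills $N_kx_{k-1}$ for $m<k$. It commutes with the terms $l>m+1$ of $N_k$. Moving it past a term $l<m$ turns it into $T_{m-1}-U_{m-1}$. In both cases the relations of $x_{k-1}$ give zero. The terms $l=m$ and $l=m+1$ have together the left factor $1+T_mU_m$, and $(T_m-U_m)(1+T_mU_m)=0$. So $\partial$ is well defined.

The product $N_kN_{k-1}$ is the sum of the $T_wU_w$ over the shortest representatives of $\Sy_k/\Sy_{k-2}$. It has the right factor $1+T_{k-1}U_{k-1}$, which kills $x_{k-2}$. Hence $\partial^2=0$. In the same way, $A_kA_{k+1}B_kB_{k+1}$ has the right factor $(1+vT_k)(1-v^{-1}U_k)$. This acts on $x_{k+1}$ as $1+zT_k-T_k^2=0$. Hence $\delta^2=0$.

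\subsection*{3. The Laplacian}

Let $0<k<\min(a,b)$, and put $X=A_{k+1}T_k$ and $Y=B_{k+1}U_k$. Then
$$A_k=1+vX,\qquad B_k=1-v^{-1}Y,\qquad N_{k+1}=1+N_kT_kU_k .$$
The elements $A_{k+1}$ and $B_{k+1}$ commute with $N_k$. They act on $x_k$ by the scalars $\alpha=[a-k]_q$ and $\beta=[b-k]_{q^{-1}}$. Therefore
$$\delta\partial x_k=N_k(1+vX)(1-v^{-1}Y)x_k,\qquad\partial\delta x_k=\alpha\beta x_k+N_kXYx_k,$$
and $\Delta=\delta\partial+\partial\delta$ satisfies
\begin{equation}\label{lap}
\Delta x_k=N_k(1+vX-v^{-1}Y)x_k+\alpha\beta x_k .
\end{equation}

Consider the Jucys--Murphy elements $L_l=T_l\cdots T_{a-1}T_{a-1}\cdots T_l$ for $1\leqslant l\leqslant a$, and their analogues $L'_l$ in the $U_m$. The sums $Z=\sum L_l$ and $Z'=\sum L_l'$ are central. They act on the irreducible module $(\lambda,\pi)$ by $Z_\lambda$ and $Z_\pi$ \cite{Ma}. The terms with $l>k$ act on $x_k$ by scalars, whose sums are $\alpha$ and $\beta$ respectively.

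We have $L_k=1+z\sum_{l>k}T_{l-1}\cdots T_k\cdots T_{l-1}$. So $L_k$ acts as $1+zX$ on any vector on which $T_m=v$ for $m>k$. Moreover $U_l\cdots U_{k-1}x_k=T_{k-1}\cdots T_lx_k$. It follows that, for $l\leqslant k$,
$$L_lx_k=(T_l\cdots T_{k-1})(U_l\cdots U_{k-1})(1+zX)x_k .$$
Summing over $l$, and arguing in the same way for $L'_l$, we get
$$Zx_k=N_k(1+zX)x_k+\alpha x_k,\qquad Z'x_k=N_k(1+zY)x_k+\beta x_k .$$
Together with \eqref{lap}, this yields
$$z\Delta x_k=\big(vZ-v^{-1}Z'-v\alpha+v^{-1}\beta+z\alpha\beta\big)x_k=\big(vZ-v^{-1}Z'-v[a-b]_q\big)x_k .$$
The last operator is central and $x_k$ generates $D_k$. Multiplying by $v$ proves (3). \qed

\end{document}
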